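\documentclass[12pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{indentfirst}

\def\0{\bar 0}
\def\1{\bar 1}
\def\la{\langle}
\def\ra{\rangle}
\def\e{\varepsilon}
\def\prf{\noindent{\it Proof.\ }}
\def\ctd{\hfill$\Box$\medskip}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathfrak D}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\title{Classification of simple unital Jordan superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify simple unital Jordan superalgebras of arbitrary dimension and characteristic $\neq2$ whose even parts are $PI$-algebras. After an extension of scalars, such a superalgebra is finite dimensional, or is a superalgebra of a superform, or is locally a Kantor double or a Cheng--Kac superalgebra. Together with a recent theorem of Shestakov and Zelmanov, this completes the classification of simple unital Jordan superalgebras in characteristic zero. In particular, those with nonzero odd part are $i$-special, except for the forms of $K_{10}$. An example shows that the word ``locally'' is needed, so the conjectured list has to be enlarged.
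\end{abstract}

\section{Definitions, examples, and the conjecture}

The ground field $F$ has characteristic $\neq2$. Ideals of superalgebras are graded, and commutativity is understood in the super sense. A superalgebra $J=J_{\0}+J_{\1}$ is {\em Jordan} if its Grassmann envelope is a Jordan algebra. We write $A=J_{\0}$, $M=J_{\1}$, and $[x,y]$ for the product of $x,y\in M$. Operators act on the right. Let $R(x)$ be the multiplication by $x$, and for even $a$ put
$$
D(x,y)=R(x)R(y)-(-1)^{|x||y|}R(y)R(x),
$$
$$
U(a)=2R(a)^2-R(a^2),\qquad \Pi(a)=R(a^2)-R(a)^2 .
$$
The operators $D(x,y)$ are derivations. A Jordan algebra is $PI$ if it satisfies an identity that fails in some special Jordan algebra. A superalgebra is {\em $i$-special} if it is a homomorphic image of a special one.

\smallskip
{\bf Example 1.} The symmetric elements of an associative superalgebra $B$ with a superinvolution $*$ form the {\em hermitian} superalgebra $H(B,*)$. The exchange superinvolution gives the superalgebras $B^{(+)}$.

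\smallskip
{\bf Example 2.} A superspace $V$ with a supersymmetric form defines the {\em superalgebra of a superform} $J(V)=F\cdot1+V$, where $vw=(v|w)1$.

\smallskip
{\bf Example 3.} The superalgebras $K_3$, $D_t$, $K_{10}$ of Kaplansky and Kac have dimensions $3$, $4$, $10$ (see \cite{Kac,RZ}). The first one is not unital.

\smallskip
{\bf Example 4.} Let $\Gamma$ be an associative commutative superalgebra with a superskew bracket $\{\,,\}$. Its {\em Kantor double} is $Kan(\Gamma)=\Gamma+\Gamma\theta$, where $\theta$ is odd, $\Gamma$ acts in the natural way, and
$$
(a\theta)(b\theta)=(-1)^{|b|+1}\{a,b\}.
$$
(Our bracket is the negative of the customary one.) The bracket is called {\em Jordan} if $Kan(\Gamma)$ is a Jordan superalgebra; see \cite{Kan,KM}. If $\Gamma=\Gamma_{(0)}+\Gamma_{(1)}$ is a second $\mathbf Z/2\mathbf Z$-grading respected by both operations, then $\Gamma_{(0)}+\Gamma_{(1)}\theta$ is a {\em twisted Kantor double}.

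We say that a unital Jordan superalgebra is {\em of Kantor type} if it has the form $Q\oplus N$, where $Q\ni1$ is an associative subsuperalgebra, $NN\subseteq Q$, and $N$ is an associative $Q$-module which is Zariski locally free on one odd generator. When $N$ is free, this is exactly a Kantor double of $Q$.

\smallskip
{\bf Example 5.} Let $\sqrt{-1}\in F$ and let $\Gamma$ be a unital associative commutative algebra with a derivation $d$. Let $W=\Gamma w_1+\Gamma w_2+\Gamma w_3$ carry the standard dot product, and let $\times$ denote $\sqrt{-1}$ times the vector product. The {\em Cheng--Kac superalgebra} $JCK(\Gamma,d)$ (see \cite{MZ,CK}) has even part $\Gamma\oplus W$, the algebra of the dot product. Its odd part is $\Gamma v\oplus W^\flat$, where $W^\flat$ is a copy of $W$. The algebra $\Gamma$ acts in the natural way, and for $a,b\in\Gamma$, $w,u\in W$
\begin{equation}\label{jck}
\begin{gathered}
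w(av)=(a\,d(w))^\flat,\qquad wu^\flat=(w\times u)^\flat,\\
[av,bv]=d(a)b-ad(b),\qquad [u^\flat,av]=au,\qquad [W^\flat,W^\flat]=0.
\end{gathered}
\end{equation}
The construction also makes sense for a superalgebra $\Gamma$ and has twisted versions (see \cite{SZ1}).

We say that $J$ is {\em of Cheng--Kac type} if there are a subalgebra $Z\subseteq A$, a faithfully flat \'etale $Z$-algebra $Z'$ with a derivation $d$, and an embedding $J\subseteq JCK(Z',d)$ extending $Z\subseteq Z'$, such that the natural map $Z'\otimes_ZJ\to JCK(Z',d)$ is bijective.

\smallskip
Shestakov and Zelmanov \cite{SZ1,SZ2} attribute the following conjecture to Cantarini and Kac. We give it in the version of \cite{SZ2}.

\begin{conj}\label{conj}
In characteristic zero, the simple Jordan superalgebras with nonzero odd part are among the following:
\begin{itemize}
\item[I)] $H(B,*)$, where $B$ is $*$-simple and $B_{\0}$ is not commutative;
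\item[II)] superalgebras of superforms, $K_3$, $D_t$, $K_{10}$ over extensions of $F$;
\item[III)] Kantor doubles and twisted Kantor doubles;
\item[IV)] Cheng--Kac superalgebras and their twisted versions.
\end{itemize}
\end{conj}

A weaker conjecture, also stated in \cite{SZ2}, is that all of them except $K_{10}$ are $i$-special.

Finite dimensional simple Jordan superalgebras were classified by Kac \cite{Kac} and Kantor \cite{Kan} in characteristic zero, and by Racine, Mart\'inez and Zelmanov \cite{RZ,MZ} in prime characteristic. The linearly compact case is due to Cantarini and Kac \cite{CK}, and the graded case of growth one to Kac, Mart\'inez and Zelmanov \cite{KMZ}. Zhelyabin and Shestakov \cite{ZhS} treated special superalgebras with associative even part, where a projective module of rank one already appears.

In \cite{SZ1}, Shestakov and Zelmanov handled unital superalgebras whose even part is finite dimensional, or is a sum of one or two algebras of nondegenerate bilinear forms. (One lemma there is corrected in \cite{SZ2}.) The strongest general result so far is the Main Theorem of \cite{SZ2}:

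\smallskip
\noindent(SZ) {\em In characteristic zero, a simple unital Jordan superalgebra with nonzero odd part is on the list of Conjecture \ref{conj} or belongs to a certain variety $Var$. The only finite dimensional simple Jordan algebras in $Var$ are algebras of bilinear forms.}
\smallskip

The case $J\in Var$ remained open. The even part is then $PI$, as are all the even parts considered in \cite{SZ1}. We settle the whole $PI$ case, with no assumption on the radical of $A$.

For a simple unital $J$, let $\tilde J$ be its scalar extension from its center to an uncountable algebraically closed field of cardinality greater than $\dim J$. The superalgebra $\tilde J$ is again simple (see \cite[Section 2]{SZ1}).

\medskip
\noindent{\bf Theorem 1.} {\em Let $J$ be a simple unital Jordan superalgebra with nonzero odd part, and let $J_{\0}$ be a $PI$-algebra. Then $\tilde J$ is finite dimensional, or is a superalgebra of a superform, or is of Kantor type, or is of Cheng--Kac type. If $\tilde J$ is infinite dimensional, it embeds in the Kantor double of a Poisson superalgebra.}

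\medskip
\noindent{\bf Theorem 2.} {\em Let $J$ be any simple unital Jordan superalgebra of characteristic zero with nonzero odd part. Then either $J\cong H(B,*)$ with $B$ a $*$-simple associative superalgebra, or the conclusion of Theorem 1 holds. In particular, $J$ is $i$-special unless $\tilde J\cong K_{10}$.}

\medskip
\noindent{\bf Theorem 3.} {\em Over an algebraically closed field of characteristic zero there is a simple unital Jordan superalgebra of Kantor type that is not on the list of Conjecture \ref{conj}.}

\medskip
Thus, for unital superalgebras, Conjecture \ref{conj} fails as stated, but holds up to extension of scalars once twisted superalgebras are replaced by locally trivial ones. The statement (SZ) is used only for Theorem 2. We do not treat nonunital superalgebras, where the list must also include the superalgebra $JS$ of \cite{CK}. Nor do we treat non-$PI$ even parts in prime characteristic.

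Several tools are borrowed. The automorphisms $U(v_i)$ are used in the spirit of \cite{SZ1}. The realization by formal functions in Section 3 goes back to Guillemin, Sternberg and Blattner \cite{GS,Bl}. That Cheng--Kac superalgebras lie in Kantor doubles was observed in \cite{KMZ}. Lemma \ref{forms} uses Razmyslov's device of absorbing traces into alternating functions.

\section{Proof of Theorem 1: the odd part as a bimodule}

In Sections 2--4 we replace $J$ by $\tilde J$. So $F$ is algebraically closed and uncountable, and ${\rm card}\,F>\dim J$. Consequently every irreducible module that occurs below has centralizer $F$. In this section we prove the following.

\begin{prop}\label{quot}
If $A$ is $PI$ and $\dim J=\infty$, then the $A$-bimodule $M$ has a one-dimensional quotient.
\end{prop}

On any $A$-bimodule we have
\begin{gather}
[R(ab),R(c)]+[R(bc),R(a)]+[R(ca),R(b)]=0,\label{o1}\\
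\begin{split}
&R(a)R(c)R(b)+R(b)R(c)R(a)+R((ab)c)\\
&\qquad=R(ab)R(c)+R(bc)R(a)+R(ca)R(b).
\end{split}\label{o2}
\end{gather}
Let $x,y,z\in M$, $t\in A$, and put $\Sigma=[x,y](tz)+[y,z](tx)+[z,x](ty)$. The Jordan superidentity gives
\begin{gather}
([x,y]t)z+([y,z]t)x+([z,x]t)y=\Sigma,\label{j1}\\
([x,y]z)t+[yt,z]x-[xt,z]y=\Sigma,\label{j2}\\
D(xt,y)-D(x,yt)\in D(A,A).\label{j3}
\end{gather}
It also shows that $[M,M]A$ is an ideal of $A$. Hence $[M,M]A+M$ is an ideal of $J$, and
\begin{equation}\label{mma}
[M,M]A=A.
\end{equation}

\begin{lem}\label{central}
Let $M_0$ be a subbimodule of $M$, and let $x,y\in M_0$, $t\in A$. Then on $M/M_0$
$$
R([x,y])R(t)=R(t)R([x,y])=R([x,y]t)=R([x,yt]).
$$
\end{lem}
\prf
Reduce modulo $M_0$ the identities \eqref{j1}, \eqref{j2}, and the identity obtained from \eqref{j2} by the substitution $(x,y,z)\mapsto(y,z,x)$.
\ctd

\begin{lem}\label{fg}
If $M$ has no one-dimensional quotient, then $M$ is finitely generated.
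\end{lem}
\prf
Write $1=\sum[x_i,y_i]a_i$, and let $M_0$ be generated by all $x_i,y_i$. Suppose that $N=M/M_0\neq0$. By Lemma \ref{central}, $R([M_0,M_0])$ contains the identity operator of $N$, and $C=R(A)=R([M_0,M_0])$ is a commutative algebra of operators on $N$.

For $z\in M_0$, $y\in M$, $t\in A$ put $g=R([ty,z])-R([y,z])R(t)\in C$. Apply the derivation $D(z,w)$, $w\in M$, to $ty$. We get $y(tD(z,w))\equiv wg \pmod{M_0}$. Therefore $Ng\subseteq yC$.

If some $g$ is not nilpotent, then the localization $N[g^{-1}]$ is a nonzero cyclic $C[g^{-1}]$-module generated by $y$. It has a one-dimensional quotient, and hence so does $N$.

If all $g$ are nilpotent, take a homomorphism $\chi:C\to F$. The functionals $\lambda_z(y)=\chi(R([y,z]))$, $z\in M_0$, satisfy $\lambda_z(yt)=\chi(R(t))\lambda_z(y)$, and they are not all zero. Both cases contradict the hypothesis.
\ctd

For a unital bimodule $N$ over a unital Jordan algebra $A$, put
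$$
K=\{c\in A\mid Nc=0\},\qquad I=\{c\in A\mid cA\subseteq K\}.
$$
By \eqref{o2}, for $c\in K$ and $a,b\in A$,
\begin{equation}\label{k1}
R((ca)b)=R(c(ab))=R(ca)R(b)+R(cb)R(a).
\end{equation}
So $I$ is the largest ideal of $A$ contained in $K$.

\begin{lem}\label{kernel}
Let $N$ be irreducible and $c,c_1\in K$. Then $R(cc_1)$ is a scalar $(c|c_1)$, and $cc_1-(c|c_1)\in I$. If $(c|K)=0$, then $AU(c)\subseteq I$.
\end{lem}
\prf
By \eqref{o1}, $R(cc_1)$ commutes with $R(A)$, so it is a scalar. By \eqref{k1}, $R((cc_1)a)=(c|c_1)R(a)$. This proves the first two claims.

Let $(c|K)=0$. Then $c^2\in I$, and $c(cA)\subseteq K$ by \eqref{k1}. Also $k=(ca)b-c(ab)\in K$. Hence
$$
R((c(ca))b)=R(c((ca)b))=R(c(c(ab)))+R(ck)=0 .
$$
Thus $c(ca)\in I$, and so $aU(c)\in I$.
\ctd

We use three known facts about Jordan $PI$-algebras.
\begin{itemize}
\item[(a)] The universal multiplication envelope of a finitely generated one is an associative $PI$-algebra \cite{Med}.
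\item[(b)] In a nondegenerate one, every nonzero ideal contains a nonzero central element \cite{FGM}.
\item[(c)] A simple unital one is finite dimensional over its center or is an algebra of a nondegenerate bilinear form \cite{Zel}.
\end{itemize}

\begin{lem}\label{semisimple}
Let $A$ be $PI$ and $N$ irreducible. Then $A/I$ is a direct sum of one or two simple algebras, each finite dimensional or of the form $J(V)$. The unit of each summand acts on $N$ as a nonzero scalar.
\end{lem}
\prf
We may assume that $I=0$. We first show that $A$ is nondegenerate. Absolute zero divisors span an ideal. If this ideal is nonzero, then $nc\neq0$ for some $n\in N$ and some absolute zero divisor $c$. So $nR(c)u=n$ for a multiplication operator $u$.

Let $A_0$ be a finitely generated unital subalgebra containing $c$ and the elements involved in $u$. Let $N_0$ be an irreducible quotient of the $A_0$-bimodule generated by $n$. Then $N_0c\neq0$. By (a) and Kaplansky's theorem, $\dim N_0<\infty$. By \eqref{k1}, an element $k$ annihilating $N_0$ lies in the ideal $I_0$ attached to $N_0$ as soon as $R(ka)=0$ for the generators $a$ of $A_0$. Hence $\dim A_0/I_0<\infty$. The image of $c$ lies in the radical of $A_0/I_0$, which annihilates irreducible bimodules \cite[Chapter VI]{Jac}. This is a contradiction.

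Let $z$ be central in $A$. The derivation $D(z,a)$ of the split extension $A+N$ vanishes on $A$, so it acts on $N$ as a scalar $\omega(a)$. Put $b=a$, $c=z$ in \eqref{o2} and commute twice with $R(z)$. We get $\omega(a)^2R(z)=\omega(a)\omega(az)$. If $\omega(a)\neq0$, then $R(z)$ is a scalar, which is absurd. So $\omega=0$, and again $R(z)$ is a scalar.

Thus the center is $F+K_1$ with $K_1\subseteq K$, and $K_1^2\subseteq F$ by Lemma \ref{kernel}. The center has no nilpotent elements, so it is $F$ or $F\oplus F$. Now apply (b) and (c). If the unit of a summand acted as zero, the whole summand would annihilate $N$.
\ctd

\begin{lem}\label{faithful}
Let $A$ be $PI$, and let $N=M/M'$ be irreducible of dimension $>1$. Then $I=0$.
\end{lem}
\prf
By Lemma \ref{central}, $R([M',M'])$ is an ideal of the multiplication algebra of $N$ that consists of scalars. Since $\dim N>1$, we get $[M',M']\subseteq K$. Put
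$$
M''=\{y\in M'\mid [y,M]\subseteq K\}.
$$
It suffices to show that the proper subspace $I+M''$ is an ideal of $J$.

1) $M''A\subseteq M''$. Let $y\in M''$, $z\in M$. Then $MD(y,z)\subseteq M'$. Hence $aD(y,z)=[ay,z]+[az,y]$ lies in $K$ for all $a\in A$, and so $[ay,z]\in K$.

2) $[M'',M]\subseteq I$. Let $y\in M''$, $z,w\in M$, $t\in K$. By \eqref{j1},
$$
([y,z]\,|\,t)\,w\equiv([y,w]\,|\,t)\,z\pmod{M'}.
$$
Since $\dim N>1$, this gives $([y,z]\,|\,K)=0$. By Lemmas \ref{kernel} and \ref{semisimple}, $[y,z]\in I$.

3) $IM\subseteq M''$. For $t\in I$ let $f(x,y,z)$ be the image of $[tx,y]z$ in $N$. By \eqref{j2} and the definition of $D(x,y)$,
\begin{equation}\label{f}
f(x,y,z)=f(z,y,x),\qquad f(x,y,z)+f(y,x,z)=z\,(tD(x,y))+M'.
\end{equation}
Suppose we know that $ID(M,M)\subseteq I$. Then $f$ is symmetric in one pair of arguments and skew in another. So $f=0$, as required.

It remains to prove that the bimodule homomorphisms
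$$
\delta(x,y):I\to A/I,\qquad t\mapsto tD(x,y)+I,
$$
vanish. We have $\delta(x,y)=\delta(y,x)$, and $\delta(xa,y)=\delta(x,ya)$ by \eqref{j3}. If $x\in M'$, then $f(x,y,z)=f(z,y,x)=0$ and $f(y,x,z)=0$. So the ideal $I+ID(x,y)$ lies in $K$, that is, $\delta(x,y)=0$. Thus $\delta$ is defined on $N\times N$.

Suppose $\delta\neq0$. Project $\delta$ to a suitable simple summand $S$ of $A/I$ and apply a linear functional on ${\rm Hom}_A(I,S)$. We obtain a nonzero symmetric form $b$ on $N$ with $b(xa,y)=b(x,ya)$.

Fix $x,y$. The summands of $A/I$ are nonisomorphic irreducible bimodules with centralizer $F$. So linearly independent homomorphisms from $I$ to them take arbitrary prescribed values at a suitable $t\in I$. Using the unit of $S$, choose $t$ so that $tD(p,q)$ acts on $N$ as the scalar $b(p,q)$ for all $p,q\in Fx+Fy$. Put $g=[tx,y]$. By \eqref{f}, in $N$ we have
$$
xg=f(x,y,x)=b(x,y)x-\tfrac12b(x,x)y,\qquad yg=f(x,y,y)=\tfrac12b(y,y)x .
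$$
Now $b(xg,y)=b(x,yg)$ reads $b(x,y)^2=b(x,x)b(y,y)$. So $b$ has rank one, and its radical is a subbimodule of codimension one in $N$. This is a contradiction.
\ctd

\begin{lem}\label{spin}
Let $A=J(V)\oplus S$, where $V$ is nondegenerate and infinite dimensional, and $S$ is zero or a simple algebra as in Lemma \ref{semisimple}. Then $M$ has a one-dimensional quotient.
\end{lem}
\prf
Let $e$ be the unit of $J(V)$, and let $J_{11},J_{12},J_{22}$ be the Peirce components for $e$ and $1-e$. Take an orthonormal system $v_1,\dots,v_n$ with span $V_n$, where $n\geq13$ and $n\equiv1\pmod4$. The involutive automorphisms $U(v_i+1-e)$ commute on $J_{11}+J_{22}$ and anticommute on $J_{12}$. So their product is an involutive automorphism. It fixes $J(V_n)\oplus S$ and equals $-1$ on $V_n^\perp$. If $\dim S=\infty$, construct the analogous automorphism for $S$; the two commute.

The fixed subalgebra in $A$ of these one or two involutions is $A_n=J(V_n)\oplus S_n$, where $S_n$ is zero or simple and finite dimensional. Let $p:A\to J(V_n)$ be the projection with kernel $V_n^\perp+S$. It kills the products of elements from different common eigenspaces in $M$.

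Let $X$ be a finite dimensional $A_n$-subbimodule of one eigenspace. Then $A_n+X$ is a subsuperalgebra. Its ideal generated by $e$ is $A_n+X$ if $[X_{12},X_{12}]\not\subseteq J(V_n)$, and is $J(V_n)+X_{11}+X_{12}$ otherwise. In both cases this ideal has a simple quotient with even part $J(V_n)$ or $J(V_n)\oplus S_n$. By the classification \cite{Kac,RZ}, a finite dimensional simple superalgebra with semisimple even part having a summand $J(V_n)$, $n\geq13$, is a superalgebra of a superform. Therefore
$$
p[X,X]\subseteq Fe,\qquad p[XV_n,X]=0,\qquad p[X_{12}+X_{22},X]=0 .
$$
Finitely generated $A_n$-bimodules are finite dimensional, so the same holds with $M$ in place of $X$.

Now let $V_n$ grow. We find that the $J(V)$-component of $[x,y]$ is $\varphi(x,y)e$ for a bilinear form $\varphi$, and that $\varphi(MV+M_{12}+M_{22},M)=0$. By \eqref{mma}, some functional $\varphi(\cdot,y)$ is nonzero. Its kernel is a subbimodule.
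\ctd

\noindent{\bf\underline{Proof of Proposition \ref{quot}.}}
Suppose that $M$ has no one-dimensional quotient. By Lemma \ref{fg}, $M$ is finitely generated, so it has an irreducible quotient. By Lemmas \ref{faithful} and \ref{semisimple}, $A$ is a sum of one or two simple algebras. By Lemma \ref{spin} they are finite dimensional. Then the finitely generated bimodule $M$ is finite dimensional too.
\ctd

\section{Proof of Theorem 1: embedding in a Kantor double}

In this section and the next we assume only that $M$ has a one-dimensional quotient.

We write elements of a Kantor double as $x=\bar x+x'\theta$. Formulas in which parities are not specified refer to the Grassmann envelope. There $\bar x$ is even and $x'$ is odd, and the formulas for homogeneous elements follow by the sign rule. In this notation
\begin{equation}\label{prod}
\overline{xy}=\bar x\bar y+\{x',y'\},\qquad (xy)'=\bar xy'+\bar yx'.
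\end{equation}
If the bracket satisfies the Leibniz rule, it follows that
\begin{equation}\label{der}
(zD(x,y))'=\{z',x'y'\},\qquad (x\Pi(a))'=\{a',a'x'\}.
\end{equation}
For any odd element $\eta$ of the underlying superalgebra, the map $x\mapsto x+\eta x'$ is an automorphism of the double. We call it a {\em shift}.

\begin{lem}\label{embed}
There is a unital embedding $J\subseteq Kan(P)$, where $P$ is a Poisson superalgebra with a homomorphism of associative superalgebras $\e:P\to F$ and a separated filtration $P=P^{(0)}\supseteq P^{(1)}=\ker\e\supseteq\cdots$, such that:
\begin{itemize}
\item[(i)] $P$ is generated as an associative superalgebra by $J'=\{x'\mid x\in J\}$ and $s^{-1}$, where $s=v'$ for some $v\in M$ and $\e(s)=1$;
\item[(ii)] $P^{(i)}P^{(j)}\subseteq P^{(i+j)}$, $\{P^{(i)},P\}\subseteq P^{(i-1)}$, $\{P^{(i)},P^{(j)}\}\subseteq P^{(i+j-2)}$;
\item[(iii)] if $f$ has order $n\geq1$, that is, $f\in P^{(n)}\setminus P^{(n+1)}$, then $\{f,x'y'\}$ has order $n-1$ for some homogeneous $x,y\in J$.
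\end{itemize}
\end{lem}
\prf
There are functionals $\lambda\neq0$ on $M$ and $\tau$ on $A$ with $\lambda(xa)=\tau(a)\lambda(x)$. Extend both by zero to $J$. Then $\lambda(xy)=\tau(x)\lambda(y)+\tau(y)\lambda(x)$ for all $x,y\in J$. Fix $v\in M$ with $\lambda(v)=1$.

Let $\DD=D(J,J)$, and let $\OO$ be the dual of the enveloping algebra of this Lie superalgebra. Then $\OO$ is an associative commutative superalgebra on which $\DD$ acts by derivations. Evaluation at $1$ is a homomorphism $\e:\OO\to F$. Every homogeneous functional on a $\DD$-module is the composite of $\e$ with a unique equivariant map to $\OO$. Put
$$
\OO^{(n)}=\{f\mid \e(fD_1\cdots D_j)=0\text{ for all } j<n,\ D_i\in\DD\}.
$$
This filtration is multiplicative, separated and complete. In particular, $f$ is invertible whenever $\e(f)\neq0$.

Let $x\mapsto x'$ and $x\mapsto\tilde x$ be the equivariant maps defined by $\lambda$ and $\tau$. By uniqueness, $(xy)'=\tilde xy'+\tilde yx'$. Let $s=v'$, let $P$ be generated by $J'$ and $s^{-1}$, and put $P^{(n)}=P\cap\OO^{(n)}$. The subalgebra $P$ is $\DD$-invariant.

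Put $\bar x=\tilde x+\eta x'$, where the odd element $\eta=\pm\tilde vs^{-1}$ is chosen so that $\bar v=0$. We still have $(xy)'=\bar xy'+\bar yx'$. Taking $y=v$ shows that $\bar x\in P$. The supersymmetric map
$$
\beta(x,y)=\overline{xy}-\bar x\bar y=\widetilde{xy}-\tilde x\tilde y
$$
is equivariant and takes values in $P$. A direct expansion gives
\begin{equation}\label{beta}
z'D(x,y)=((zx)y-(zy)x)'=\beta(z,x)y'-\beta(z,y)x'.
\end{equation}
For the odd element $v$ this says $z'D(v,v)=\pm2s\beta(z,v)$. Now take $y=v$ in \eqref{beta}. It follows that, for each $x$, the rule $z'\mapsto\beta(z,x)$ extends to a derivation of $P$ belonging to $P\DD$.

Since $\beta$ is supersymmetric, $\{x',y'\}=\beta(x,y)$ extends to a superskew biderivation of $P$. Indeed, define $\{\cdot,g\}$ by the Leibniz rule from an expression of $g$ in the generators. The values of this derivation on $J'$ depend only on $g$.

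The bracket is $\DD$-invariant, and by \eqref{beta} $D(x,y)$ acts on $P$ as $\{\cdot,x'y'\}$. Hence the Jacobian of $f,g,h$ vanishes for $h=x'y'$. The Jacobian is a derivation in $h$, and it kills $s^2$ and $sJ'$. So it vanishes identically.

Thus $P$ is a Poisson superalgebra and $x\mapsto\bar x+x'\theta$ is a unital homomorphism. It is injective because $J$ is simple. Properties (i) and (iii) hold by construction. Since $\{\cdot,g\}\in P\DD$, we have $\{P^{(i)},P\}\subseteq P^{(i-1)}$. In particular $\e\{P^{(2)},P\}=0$. Together with the invariance of the bracket, this gives the last inclusion in (ii).
\ctd

Put $Q=J\cap P=\{x\in J\mid x'=0\}$. This is an associative subsuperalgebra, and $J$ is an associative $Q$-module.

\begin{lem}\label{kantor}
If $Q\neq F$, then $J$ is of Kantor type.
\end{lem}
\prf
Let $L=J'$, a $Q$-submodule of $P$, and let $L^*$ be the span of $\{L,Q\}$. For $q\in Q$ and $x,y\in J$, \eqref{prod} gives
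\begin{equation}\label{assoc}
(qx)y-q(xy)=\{y',q\}x'\in Q .
\end{equation}
So $\mathfrak q=L^*L$ is an ideal of $Q$, and $\mathfrak qJ$ is an ideal of $J$. By Lemma \ref{embed}(iii), $L^*\neq0$. Since $s\in L$, also $\mathfrak q\neq0$. Hence $1=\sum q_ix_i$ with $q_i\in\mathfrak q$, $x_i\in J$.

By \eqref{assoc}, every $z\in J$ is congruent to $\sum q_i(x_iz)$ modulo $Q$. So $L=\sum q_iL$. For $l^*\in L^*$ and $l\in L$ we have $(l^*l)L\subseteq\mathfrak ql$. Thus $L$ is finitely generated and $L=\mathfrak qL$. Since $L$ contains the free module $Qs$, Nakayama's lemma gives $\mathfrak q=Q$.

Write $1=\sum l_j^*y_j'$ with homogeneous $l_j^*\in L^*$, $y_j\in J$. At each maximal ideal of $Q$ some term $l_j^*y_j'$ is a unit. Its two factors are then even, and $L$ is locally free on $y_j'$.

The map $l\mapsto\sum(ll_j^*)y_j=l\eta+l\theta$, where $\eta=\sum l_j^*\bar y_j$ is odd, takes $L$ into $J$. After a shift we therefore have $J=Q\oplus L\theta$. Finally, $(L\theta)^2\subseteq J\cap P=Q$.
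\ctd

\section{Proof of Theorem 1: the case $Q=F$}

Now let $Q=F$. Let $\hat P$ be the completion of $P$, and let $\hat J=\hat A+\hat M$ be the closure of $J$ in $Kan(\hat P)$. Then $\hat J$ is a Jordan superalgebra, and properties (ii), (iii) of Lemma \ref{embed} hold in $\hat P$.

Denote by $f^\circ$ the class of $f$ in $T=\hat P/(F+\hat P^{(2)})$. The space $T$ is spanned by the classes of elements of $J'$. By (iii), the form $\la f,g\ra=\e\{f,g\}$ is nondegenerate on $T$. It is skew on $T_{\0}$ and symmetric on $T_{\1}$. Put $r=\dim T_{\1}$ and $k=\min(r,3)$.

\begin{lem}\label{lift}
After a shift, $\hat A$ contains elements $w_i=\xi_i\theta$, $1\leq i\leq k$, with $\{\xi_i,\xi_j\}=\delta_{ij}$, and $\hat M$ contains an element $v=s\theta$ with $\e(s)=1$ and $\{s,\xi_i\}=0$. We have $\hat P=C\otimes\Lambda(\xi_1,\dots,\xi_k)$, where $C$ is the centralizer of the $\xi_i$. If $r\leq3$, then $C$ is purely even. If in addition $T_{\0}=0$, then $C=F$.
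\end{lem}
\prf
The map $a\mapsto\e(\bar a)+(a')^\circ$ is an epimorphism $\hat A\to J(T_{\1})$. If $a$ is in its kernel, then the two coefficients of $a^n$ have orders at least $n$ and $n+1$. So $a^n\to0$.

We lift orthonormal vectors of $T_{\1}$ one at a time. Take a preimage of the $i$-th vector, apply $\Pi(w_1)\cdots\Pi(w_{i-1})$ to get an element $a$, and put $w_i=a(a^2)^{-1/2}$. Then $w_iw_j=\delta_{ij}$.

Replace $v$ by $v\Pi(w_1)\cdots\Pi(w_k)$. Then $vw_i=0$, and still $\e(v')=1$. Make a shift so that $\bar v=0$, and put $s=v'$, $\xi_i=w_i'$. The relations $vw_i=0$ give $\bar w_i=0$ and $\{s,\xi_i\}=0$. The odd derivations $\{\cdot,\xi_i\}$ anticommute and have square zero, which gives the decomposition of $\hat P$.

Let $f\in C$ have order $n\geq1$. By (iii), $\{f,g\}$ has order $n-1$ for some homogeneous $g$. The multiples of the $\xi_i$ in $g$ do not contribute to this, so we may take $g\in C$. By (ii), $g^\circ\neq0$. If $r\leq3$, then $C^\circ$ is even, and so $g$ is even. A nonzero odd $f\in C$ would thus lead to an odd element of order $0$, which is impossible. If $C^\circ=0$, no such $f$ exists at all.
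\ctd

If $r=0$, then $A\subseteq Q=F$, and $J$ is a superalgebra of a superform. So let $r\geq1$.

The operators $U(w_i)=1-2\Pi(w_i)$ are commuting involutive automorphisms of $\hat J$. The {\em support} of a common eigenvector $x$ is
$$
\{i\mid xU(w_i)=x\}=\{i\mid xw_i\neq0\}.
$$
The support of a nonzero product is the complement of the symmetric difference of the supports of the factors.

\begin{lem}\label{nuclear}
(a) Let $a,b$ be even elements of the Kantor double of any Poisson superalgebra $P$, and let $c=b\Pi(a)$. The elements $x$ with $x'\in a'P+b'P$ form a subsuperalgebra containing the image of $D(a,b)$. For each of them $x\Pi(a)\Pi(c)\in P$.

(b) Let $i\neq j$. If the supports of $x,y\in\hat J$ meet $\{i,j\}$ in $\{i\}$ and $\{j\}$ respectively, then $xy=0$.
\end{lem}
\prf
(a) The first claim follows from \eqref{prod} and \eqref{der}. Let $x'=a'g+b'h$ and $y=x\Pi(a)$. By \eqref{der}, $c'=\{a',a'b'\}\in a'P+b'P$ and $y'=c'h+a'b'\{a',h\}$. Hence $c'y'=0$, and $(y\Pi(c))'=0$.

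(b) By (a), for $a,b\in A$ and $x,y\in JD(a,b)$ we have $(xy)\Pi(a)\Pi(c)\in Q=F$. By continuity the same holds in $\hat J$. Take $a=w_i$ and $b=c=w_j$. The operator $D(w_i,w_j)^2$ acts on the given $x$ and $y$ as $-1$. Their product is annihilated by $w_i$ and $w_j$. So $xy=(xy)\Pi(w_i)\Pi(w_j)\in F$, which forces $xy=0$.
\ctd

Write $\xi=\xi_1$, and let $E$ be the centralizer of $\xi$. For $z\in E$ put $z_\pm=z\pm z\xi\theta$. Consider the Peirce decomposition of $\hat J$ for $e_{1,2}=\frac12(1\pm w_1)$. The components $\hat J_{11}$ and $\hat J_{22}$ consist of the elements $z_+$, $z\in Z_+$, and $z_-$, $z\in Z_-$, where $Z_\pm$ are closed unital subalgebras of $E$. The elements of $\hat J_{12}$ have the form $p\theta+q\xi$ with $p,q\in E$. Let $Y$ be the space of the coefficients $p$ that occur. By \eqref{prod},
\begin{gather}
z_\pm(p\theta+q\xi)=zp\,\theta+(zq\pm\{p,z\})\xi,\label{act}\\
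(p\theta+q\xi)(p_1\theta+q_1\xi)=\{p,p_1\}-(qp_1+q_1p)\xi\theta,\label{mult}\\
(p\theta+q\xi)D(y_\pm,z_\pm)=\pm2p\{y,z\}\xi.\label{comm}
\end{gather}
The last formula follows from \eqref{act}. Hence
$$
s\in Y,\qquad Z_\pm Y\subseteq Y,\qquad \{Y,Y\}\subseteq Z_++Z_- .
$$
The derivations $D(\hat J_{12},\hat J_{12})$ preserve the Peirce components. So $Y$ and $Z_\pm$ are invariant under $\{\cdot,YY\}$ by \eqref{der}. Since $J'\subseteq Y+E\xi$, property (iii) gives:

\smallskip
\noindent$(*)$ {\em If a subspace of $E$ is invariant under $\{\cdot,YY\}$ and contains an element of order $n\geq1$, then it contains an element of order $n-1$.}

\begin{lem}\label{isotropic}
$\la Z_+,Z_+\ra=\la Z_-,Z_-\ra=0$. If $r=1$, then $\{Z_+,Z_+\}=\{Z_-,Z_-\}=0$.
\end{lem}
\prf
If $r=1$, then $\hat P_{\1}=C\xi$, and so $a'b'=0$ for $a,b\in A$. By \eqref{der}, $MD(A,A)\subseteq M\cap Q=0$. Pass to the closure and apply \eqref{comm} to $v$.

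If $r\geq2$, then by Lemma \ref{nuclear}(b) the eigenvectors whose supports meet $\{1,2\}$ span a subsuperalgebra. It contains $w_2D(y_\pm,z_\pm)=\pm2\xi_2\{y,z\}\xi_1$. This element is annihilated by $w_1$ and $w_2$, so it is zero. Hence $\e\{y,z\}=0$.
\ctd

\begin{lem}\label{cases}
Either $J$ is finite dimensional, or $J$ is a superalgebra of a superform, or the following holds after a possible change of sign of $w_1$: $r=3$, and $Z_+$ contains an odd element $z$ with $z^\circ\neq0$ and an even element $t$ with $\la t,s\ra\neq0$.
\end{lem}
\prf
Put $U_\pm=Z_\pm^\circ$ and $V=(Y\cap\ker\e)^\circ$. The form is nondegenerate on $E^\circ=V+Fs^\circ$. Since $Z_\pm s\subseteq Y$, we have $U_\pm\subseteq V$.

\smallskip
{\bf Case 1.} $U_+=U_-=0$. By $(*)$, $Z_+=Z_-=F$. For $x,y\in\hat J_{12}$ write $xy=\beta_1(x,y)e_1+\beta_2(x,y)e_2$, and put $\kappa=\beta_1-\beta_2$. The linearized Jordan identity for $x,y,z,e_1$ gives
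$$
\kappa(x,y)z+\kappa(y,z)x+\kappa(z,x)y=0 .
$$
If $\kappa\neq0$, then $\dim\hat J_{12}\leq2$. If $\kappa=0$, then $\hat J$ is a superalgebra of a superform, and so is its unital subsuperalgebra $J$.

\smallskip
{\bf Case 2.} $\la U_++U_-,V\ra\neq0$. Say $\la z,p\ra=1$ for homogeneous $z\in Z_+$ and $p\in Y\cap\ker\e$. For all homogeneous $p_1\in Y\cap\ker\e$,
$$
\{z,pp_1\}^\circ=p_1^\circ\pm\la z,p_1\ra p^\circ\in U_+ .
$$
If $p$ were even, then $p_1=p$ would give $2p^\circ\in U_+$, contrary to Lemma \ref{isotropic}. So $p$ and $z$ are odd, and $V=U_++Fp^\circ$. The odd part of $E^\circ$ is nondegenerate and has a nonzero totally isotropic hyperplane. Hence it has dimension $2$, and $r=3$.

If $T_{\0}=0$, then $\dim J<\infty$ by Lemma \ref{lift}. Otherwise $T_{\0}=(U_+)_{\0}+Fs^\circ$ is nonzero and nondegenerate, which provides $t$.

\smallskip
{\bf Case 3.} $U_++U_-\neq0$ and $\la U_++U_-,V\ra=0$. We show that this is impossible. Here $U_++U_-=Ft^\circ$, where $t$ is even, $\e(t)=0$, $\la t,s\ra\neq0$, and, say, $t\in Z_+$. For $p\in Y\cap\ker\e$,
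$$
\{tp,s\}^\circ=\la t,s\ra p^\circ+\la p,s\ra t^\circ\in Ft^\circ .
$$
So $V=Ft^\circ$ and $r=1$. Hence $E$ is even, $\hat A=\hat J_{11}+\hat J_{22}$, and $\hat M=\hat J_{12}$.

The elements $\{z,p\}p_1-\{z,p_1\}p$, where $z\in Z_\pm$ and $p,p_1\in Y$, span an invariant subspace of $\ker\e$. By $(*)$ they vanish. Let $a=z_\pm$, and let $x,y\in\hat M$ with $x'=p$, $y'=p_1$. By \eqref{der}, $aD(x,y)=\{z,pp_1\}_\pm$ up to a fixed sign. So by \eqref{act} the $\theta$-coefficient of
$$
(aD(x,x))y-(aD(x,y))x
$$
is $\pm p(\{z,p\}p_1-\{z,p_1\}p)=0$. For $a\in A$ and $x,y\in M$ the displayed element therefore lies in $M\cap Q=0$. By continuity it vanishes throughout $\hat J$.

Take $a=t_+$ and $x=v$. Then $aD(v,v)=u_+$, where $u=\pm2s\{t,s\}$ is invertible in $Z_+$. By Lemma \ref{isotropic}, \eqref{act} makes $\hat M$ an associative $Z_+$-module. Hence $\hat M=\hat J_{11}v$. Substituting two elements of $\hat J_{11}v$ in \eqref{mult} and using $\{Z_+,Z_+\}=0$, we find $\{p,p_1\}+qp_1+q_1p=0$. This means that their product lies in $\hat J_{11}$. So $[M,M]A\subseteq\hat J_{11}$, contrary to \eqref{mma}.
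\ctd

\begin{lem}\label{table}
In the last alternative of Lemma \ref{cases}, $\hat J\cong JCK(\Gamma,d)$, where $\Gamma$ is a local algebra and $d(\Gamma)$ contains a unit.
\end{lem}
\prf
Let $\{i,j,l\}=\{1,2,3\}$ and $\Xi=\xi_1\xi_2\xi_3$. The eigenspaces of $\hat J$ consist of elements of the following shapes, with $c,\tilde c\in C$:
$$
\begin{array}{lll}
\Gamma:&c+\tilde c\,\Xi\theta,&\text{support }\{1,2,3\};\\
\Gamma w_i:&c\,\xi_i\theta+\tilde c\,\xi_j\xi_l,&\text{support }\{i\};\\
N:&c\,\theta+\tilde c\,\Xi,&\text{support }\emptyset;\\
X_i:&c\,\xi_i+\tilde c\,\xi_j\xi_l\theta,&\text{support }\{j,l\}.
\end{array}
$$
We call $c$ the {\em leading coefficient}. By Lemma \ref{nuclear}(b),
\begin{equation}\label{zero}
(\Gamma w_i)(\Gamma w_j)=(\Gamma w_i)X_i=[X_i,X_j]=0\qquad(i\neq j).
\end{equation}

The odd element $z\in Z_+$ has the form $c_2\xi_2+c_3\xi_3$. We have $z^\circ\neq0$ and $\e(c_2)^2+\e(c_3)^2=\la z,z\ra=0$. So $c_2$ and $c_3$ are invertible. The $X_2$-component of $z_+$ is $c_2\xi_2+c_3\xi_3\xi_1\theta$. Multiplying it by $w_1$ and $w_3$, we see that each $X_i$ contains an element $y_i$ with both coefficients invertible.

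An element with leading coefficient zero is zero. For $X_i$ multiply it by $y_j$, and for $\Gamma w_i$ multiply it by $y_i$, and use \eqref{zero}. The case of $\Gamma$ reduces to $\Gamma w_1$ on multiplying by $w_1$. The case of $N$ reduces to $\Gamma$ on multiplying by $v$.

Multiplication by an element of $\Gamma$ multiplies leading coefficients. So we may identify $\Gamma$ with a local subalgebra of $C$, and all eigenspaces are associative $\Gamma$-modules. The relation $(aw_1)(bw_2)=0$ gives $\{a,b\}=0$ for $a,b\in\Gamma$.

For $x\in X_i$ and $y\in N$, the leading coefficient of $[x,y]\in\Gamma w_i$ is, up to sign, the product of those of $x$ and $y$. Taking $y=v$, and then $x=y_i$, we get $X_i=\Gamma x_i$ and $N=\Gamma v$, where $[x_i,v]=w_i$.

Put $d(a)=[av,v]=s\{s,a\}$. This is a derivation of $\Gamma$. It takes a unit value on the $\Gamma$-component of $t_+$. Comparing leading coefficients, we obtain
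\begin{gather*}
(aw_i)(bw_i)=ab,\qquad [av,bv]=d(a)b-ad(b),\\
[ax_i,bv]=abw_i,\qquad [ax_i,bx_i]=0,\\
(aw_i)(bv)=\pm d(a)bx_i,\qquad (aw_i)(bx_j)=ab(w_ix_j)\in X_l .
\end{gather*}
The sign is $+$, as one sees by applying the derivation $R(v)^2$ to $aw_i$.

The derivations $D(w_i,w_j)$ kill $\Gamma$ and $v$, so they rotate the $x_i$ in the same way as the $w_i$. Applying them to $w_ix_i=0$ and to $w_ix_j\in\Gamma x_l$ shows that $w_ix_j=\gamma\epsilon_{ijl}x_l$ for some $\gamma\in\Gamma$. Since $R(w_1)^2=1$ on $X_2$, we have $\gamma=\pm\sqrt{-1}$. Changing the signs of $w_3$ and $x_3$ if necessary, we arrive at \eqref{jck} with $x_i=w_i^\flat$.
\ctd

\begin{lem}\label{forms}
In the situation of Lemma \ref{table}, $J$ is of Cheng--Kac type.
\end{lem}
\prf
We use the notation of Example 5. Let $\pi:\Gamma\oplus W\to\Gamma$ be the projection. For $m=\ell(m)v+u^\flat$ put $\nabla_mw=\ell(m)d(w)+w\times u$, so that $wm=(\nabla_mw)^\flat$. Given $m,m_1\in M$, put
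$$
\partial=\ell(m)\ell(m_1)d,\qquad \nabla=\ell(m_1)\nabla_m .
$$
The pair $(\partial,\nabla)$ is a derivation of the dot and vector products. For an even element $a=\pi(a)+w$,
\begin{equation}\label{nabla}
[am,m_1]=\pi(a)[m,m_1]+\partial(\pi(a))+\nabla w .
\end{equation}
In particular $D(m,m_1)$ commutes with $\pi$ and acts on $\Gamma$ as $2\partial$. We call a subspace of $\Gamma$ {\em invariant} if all such $\partial$ preserve it.

Put $Z=J\cap\Gamma$, $W_J=J\cap W$, $L=\ell(M)$. Let $Z^+$ be the algebra generated by $\pi(A)$. Both $Z$ and $Z^+$ are invariant.

\smallskip
1) {\em If $\mathfrak a\subseteq Z$ is a nonzero invariant subspace, then $\mathfrak aZ^+=Z^+$.}

Let $W^+$ be the $Z^+$-span of the $W$-components of elements of $A$. Then $W^+\cdot W^+\subseteq Z^+$, and $\nabla W^+\subseteq W^+$ by \eqref{nabla}. Put
$$
\tilde Z=Z^++(W^+\times W^+)\cdot W^+,\qquad \tilde W=\tilde Z\,(W^++W^+\times W^+).
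$$
The usual identities of vector algebra show that $\tilde Z$ is an invariant ring, integral over $Z^+$. They also give $\tilde W\cdot\tilde W\subseteq\tilde Z$, $\tilde W\times\tilde W\subseteq\tilde W$, and $\nabla\tilde W\subseteq\tilde W$. Let $\mathfrak b=\mathfrak a\tilde Z$. By \eqref{jck} and \eqref{nabla}, the subspace
$$
\mathfrak b+\mathfrak b\tilde W+\mathfrak bM+\{u^\flat\mid Lu\subseteq\mathfrak b\tilde W\}
$$
of $\hat J$ is stable under multiplication by $J$. It contains $\mathfrak a$, so it contains $1$. Thus $\mathfrak a\tilde Z=\tilde Z$, and integrality gives $\mathfrak aZ^+=Z^+$.

\smallskip
2) {\em $Z^+=Z$, $A=Z\oplus W_J$, and $W_J$ is a projective $Z$-module of rank $3$ with unimodular form.}

All associators of $A$ lie in $W_J$. For $w\in W_J$ and $a,b,c\in A$ we have $(aw,b,c)=\pi(a)(w,b,c)$. So $\mathfrak a=(W_J,A,A)\cdot W_J$ satisfies $\pi(A)\mathfrak a\subseteq Z$.

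Let $\mathfrak d$ be the span of the determinants $\det(a_1,\dots,a_4)$, $a_i\in A$, taken in the basis $1,w_1,w_2,w_3$. The trace of $R(a)$ on $\Gamma\oplus W$ is $4\pi(a)$, so
$$
\sum_i\det(a_1,\dots,aa_i,\dots,a_4)=4\pi(a)\det(a_1,\dots,a_4).
$$
Hence $\mathfrak d$ is a $Z^+$-module. Also $\det(a_1,\dots,a_4)\det(b_1,\dots,b_4)=\det(\pi(a_ib_j))$, and so $\mathfrak a^4\mathfrak d^2\subseteq Z$.

Both $\mathfrak a$ and $\mathfrak d$ are invariant. Both contain units of $\Gamma$, because $J$ is dense in $\hat J$. By 1), $\mathfrak a^4\mathfrak d^2=Z^+$. Therefore $Z^+=Z$, $A=Z\oplus W_J$, and $\mathfrak d^2=Z$.

Consequently the determinants $\det(u_i\cdot u_j^*)$, where $u_i,u_j^*\in W_J$ and $1\leq i,j\leq3$, generate the unit ideal of $Z$. Where such a determinant is invertible, Cramer's rule shows that $u_1,u_2,u_3$ is a basis of $W_J$ with invertible Gram matrix.

\smallskip
3) Put $L^*=Ld(Z)$. Then $LL^*$ is a nonzero invariant ideal of $Z$, so $LL^*=Z$ by 1). Thus $M/(M\cap W^\flat)\cong L$ is an invertible $Z$-module. The relations
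$$
[u^\flat,m]=\ell(m)u,\qquad (zw)m-z(wm)=(\ell(m)d(z)w)^\flat
$$
give $M\cap W^\flat=(L^*W_J)^\flat$. It follows that $W_J\times W_J\subseteq W_J$.

Choose a faithfully flat \'etale $Z$-algebra $Z'$ over which $L$ becomes free and $W_J$ acquires an orthonormal basis $u_1,u_2,u_3$. Multiplying $u_3$ by a square root of $1$ in $Z'$, we may assume that $u_1\times u_2=\sqrt{-1}\,u_3$. The derivation $d$ extends uniquely to $\Gamma'=Z'\otimes_Z\Gamma$, and the operators $\partial$ preserve $Z'$. By flatness, $Z'\otimes_ZJ\subseteq JCK(\Gamma',d)$.

Take $m\in Z'\otimes_ZM$ such that $\ell=\ell(m)$ generates $Z'\otimes_ZL$. The matrix $(\ell\nabla_mu_i\cdot u_j)$ is skew with entries in $Z'$. So $\ell\nabla_mu_i=u_i\times u$ for some $u\in Z'\otimes_ZW_J$ and all $i$. Subtracting $(\ell^{-1}u)^\flat$ from $m$, we get $u_im=0$. The elements $1$, $u_i$, $m$, $(\ell^{-1}u_i)^\flat$ now form a $Z'$-basis of $Z'\otimes_ZJ$. They multiply according to \eqref{jck}, with the derivation $\ell^2d$ of $Z'$.
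\ctd

\noindent{\bf\underline{Proof of Theorem 1.}}
Let $\dim J=\infty$. By Proposition \ref{quot} and Lemma \ref{embed}, $J\subseteq Kan(P)$. If $Q\neq F$, then $J$ is of Kantor type by Lemma \ref{kantor}. If $Q=F$, then $J$ is a superalgebra of a superform or is of Cheng--Kac type, by Lemmas \ref{lift}, \ref{cases}, \ref{table} and \ref{forms}.
\ctd

\section{Proof of Theorem 2}

By (SZ), $J$ lies in $Var$ or is on the list of Conjecture \ref{conj}. We check that $A$ is $PI$ unless $J$ is of type I. If $J\in Var$, then $A$ satisfies an identity that fails in $M_3(F)^{(+)}$. For type II the claim is clear.

By \cite{MSZ}, the Kantor double of any Jordan bracket embeds in the Kantor double of a Poisson bracket and is $i$-special. So for type III, Lemma \ref{nuclear}(a) gives the identity
$$
y\Pi(f)=0,\qquad\text{where } f=xD(a,b)\Pi(a)\Pi(b\Pi(a)).
$$
In a free associative algebra, $D(a,b)=\pm\frac14{\rm ad}[a,b]$ and $\Pi(a)=\frac14({\rm ad}\,a)^2$. So this identity fails there.

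For type IV, the ideal generated by the odd part of the coefficient superalgebra is proper and $d$-invariant. Since $J$ is simple, we may factor it out. Then $A$ lies in an algebra of a bilinear form over a commutative ring, so it is $PI$.

Thus $J$ is hermitian or Theorem 1 applies. Hermitian superalgebras are special. If $\dim\tilde J=\infty$, then $J\subseteq Kan(P)$ is $i$-special. If $\dim\tilde J<\infty$, then by \cite{Kac,Kan} $\tilde J$ is hermitian, a superalgebra of a superform, $D_t$, a Kantor double, or $K_{10}$. The first three kinds are special and the fourth is $i$-special.
\ctd

\section{Proof of Theorem 3}

The construction is of the kind studied in \cite{ZhS,Zh} and, for Riemann surfaces, in \cite{LM}. What matters here is the choice of a curve with nontrivial tangent bundle.

Let $X$ be a smooth projective curve of genus $g\geq2$. The map $p\mapsto(2g-2)p$ from $X$ to its Picard variety is not constant. So we can choose $p$ such that $(2g-2)p$ is not a canonical divisor. Let $Z$ be the coordinate ring of $X\setminus\{p\}$. Then the invertible $Z$-module ${\rm Der}\,Z$ is not free. A theta characteristic gives an invertible module $M$ with $M\otimes_ZM\cong{\rm Der}\,Z$.

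If $m$ is a local generator of $M$ and $m\otimes m$ corresponds to $\partial$, put
$$
[am,bm]=\partial(a)b-a\partial(b).
$$
This does not depend on the choice of $m$. It makes $J=Z+M$ a subsuperalgebra of a Kantor double of vector type over the field of fractions of $Z$. So $J$ is a Jordan superalgebra of Kantor type.

The operator $D(am,bm)$ acts on $Z$ as $2ab\,\partial$. Hence $D(M,M)$ induces all of ${\rm Der}\,Z$, and $[M,M]=Z$. The even part of a proper ideal of $J$ is invariant under ${\rm Der}\,Z$, so it is zero. Its odd part then annihilates $M$, so it is zero too. Thus $J$ is simple.

The even part of a unital superalgebra of type I or II is a finite sum of simple algebras. For type IV it is not associative. So $J$ is of none of these types.

Suppose that $J=\Gamma_{(0)}+\Gamma_{(1)}\theta$ is a twisted Kantor double. This includes ordinary doubles, by adjoining to $\Gamma$ a square root of $1$. An odd $x\in\Gamma_{(0)}$ satisfies $R(x)^2=0$, whereas in $J$ we have $R(x)^2\neq0$ for every nonzero odd $x$. So $M\subseteq\Gamma_{(1)}\theta$, and $\Gamma_{(0)}=[M,M]=Z$. In particular $\Gamma$ is unital.

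By \cite{KM}, a Jordan bracket on a unital superalgebra has the form
$$
\{a,b\}=\{a,b\}_0+\delta(a)b-a\delta(b),
$$
where $\delta=\{\cdot,1\}$ is a derivation and $\{\,,\}_0$ is a biderivation. For $c\in Z$ and $a\theta,b\theta\in M$ this gives
$$
cD(a\theta,b\theta)=\pm\big(\{c,ab\}_0+2ab\,\delta(c)\big).
$$
A skew biderivation of the coordinate ring of a smooth curve is zero, and $ab\in Z$. Therefore ${\rm Der}\,Z=Z\delta$ is free, a contradiction.
\ctd

\begin{thebibliography}{99}

\bibitem{Bl} R.\,J.\,Blattner, Induced and produced representations of Lie algebras, Trans. Amer. Math. Soc. 144 (1969), 457--474.

\bibitem{CK} N.\,Cantarini, V.\,G.\,Kac, Classification of linearly compact simple Jordan and generalized Poisson superalgebras, J. Algebra 313 (2007), 100--124.

\bibitem{FGM} A.\,Fern\'andez L\'opez, E.\,Garc\'ia Rus, F.\,Montaner, Goldie theory for Jordan algebras, J. Algebra 248 (2002), 397--471.

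\bibitem{GS} V.\,Guillemin, S.\,Sternberg, An algebraic model of transitive differential geometry, Bull. Amer. Math. Soc. 70 (1964), 16--47.

\bibitem{Jac} N.\,Jacobson, Structure and Representations of Jordan Algebras, Amer. Math. Soc., Providence, 1968.

\bibitem{Kac} V.\,G.\,Kac, Classification of simple $\mathbf Z$-graded Lie superalgebras and simple Jordan superalgebras, Comm. Algebra 5 (1977), 1375--1400.

\bibitem{KMZ} V.\,G.\,Kac, C.\,Mart\'inez, E.\,Zelmanov, Graded simple Jordan superalgebras of growth one, Mem. Amer. Math. Soc. 150 (2001), no. 711.

\bibitem{Kan} I.\,L.\,Kantor, Jordan and Lie superalgebras determined by a Poisson algebra, Amer. Math. Soc. Transl. Ser. 2, 151 (1992), 55--80.

\bibitem{KM} D.\,King, K.\,McCrimmon, The Kantor construction of Jordan superalgebras, Comm. Algebra 20 (1992), 109--126.

\bibitem{LM} S.\,Leidwanger, S.\,Morier-Genoud, Superalgebras associated to Riemann surfaces: Jordan algebras of Krichever--Novikov type, arXiv:1104.4291.

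\bibitem{MSZ} C.\,Mart\'inez, I.\,Shestakov, E.\,Zelmanov, Jordan superalgebras defined by brackets, J. London Math. Soc. 64 (2001), 357--368.

\bibitem{MZ} C.\,Mart\'inez, E.\,Zelmanov, Simple finite-dimensional Jordan superalgebras of prime characteristic, J. Algebra 236 (2001), 575--629.

\bibitem{Med} Yu.\,A.\,Medvedev, Representations of finitely generated Jordan PI-algebras, Math. USSR-Izv. 32 (1989), 63--76.

\bibitem{RZ} M.\,Racine, E.\,Zelmanov, Simple Jordan superalgebras with semisimple even part, J. Algebra 270 (2003), 374--444.

\bibitem{SZ1} I.\,Shestakov, E.\,Zelmanov, Simple Jordan superalgebras with the even parts of Clifford type, arXiv:2503.08164.

\bibitem{SZ2} I.\,Shestakov, E.\,Zelmanov, Simple unital Jordan superalgebras, arXiv:2606.08354.

\bibitem{Zel} E.\,Zelmanov, On prime Jordan algebras II, Siberian Math. J. 24 (1983), 73--85.

\bibitem{Zh} V.\,N.\,Zhelyabin, New examples of simple Jordan superalgebras over an arbitrary field of characteristic zero, arXiv:1007.2772.

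\bibitem{ZhS} V.\,N.\,Zhelyabin, I.\,P.\,Shestakov, Simple special Jordan superalgebras with associative even part, Siberian Math. J. 45 (2004), 860--882.

\end{thebibliography}

\end{document}
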